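\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}

\title{Absence of coexistence in the rock--paper--scissors\\ particle system with one fast species}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the cyclic particle system on $\Z^d$ in which type $1$ invades type $3$ at rate $\beta_1$, type $2$ invades type $1$ at rate $\beta_2$, and type $3$ invades type $2$ at rate $\beta_3$. A problem of Durrett asks for a proof that on $\Z^2$ the three types coexist for all positive rates. We show that this is false. In every dimension and for every finite range, if $\beta_1<\beta_2$ and $\beta_3$ is large enough, then the only extremal invariant measures are the three point masses on constant configurations. For these rates the process clusters from every translation invariant initial law. Moreover, from any initial configuration, the expected number of flips of a site up to time $t$ is $O(t^{1-\alpha})$ for some $\alpha>0$.
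\end{abstract}

\section{Introduction}
The subject of this work is the set of invariant measures of the cyclic particle system with three types, also called the spatial rock--paper--scissors model. It describes three species in a common habitat, each of which displaces one competitor and is displaced by the other.

Let $\cN\subset\Z^d\setminus\{0\}$ be a finite set that contains the unit vectors and is invariant under a change of sign of any coordinate. The nearest neighbors are an example, and so is $\{x:0<|x|_p\le R\}$ for any $R\geq1$ and $1\le p\le\infty$. We call $x$ and $y$ neighbors if $y-x\in\cN$. The \emph{cyclic particle system} is the Markov process $\{\zeta_t\}_{t\ge0}$ on $\{1,2,3\}^{\Z^d}$ with flip rates
\begin{align*}
c(x,\zeta,3\to1)&=\beta_1\,n_1(x,\zeta),\\
c(x,\zeta,1\to2)&=\beta_2\,n_2(x,\zeta),\\
c(x,\zeta,2\to3)&=\beta_3\,n_3(x,\zeta),
\end{align*}
where $\beta_1,\beta_2,\beta_3>0$ and $n_i(x,\zeta)$ is the number of neighbors of $x$ of type $i$. The point mass $\mu_i$ on the configuration identically equal to $i$ is invariant. One says that there is \emph{coexistence} if some invariant measure is concentrated on configurations with infinitely many sites of each type.

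The model goes back to Tainaka \cite{Tainaka} and to Bramson and Griffeath \cite{BG}. On $\Z$, with nearest neighbors and equal rates, every site flips infinitely often \cite{BG} and the process clusters \cite{FL}. On $\Z^2$, simulations show coexistence, also for unequal rates \cite{DL,FA}. Durrett and Levin \cite{DL} studied the system as the cyclic case of a model of Silvertown et al.\ \cite{Silvertown} for competing grasses. For all positive rates, its mean-field equation has an interior equilibrium surrounded by periodic orbits, and in their classification this predicts coexistence in the spatial model. The prediction is Problem 7 in Durrett's list of nine open problems \cite{Durrett}:
\begin{quote}
``Show that coexistence always occurs in the cyclic case of Silvertown's model.''
\end{quote}

We answer this problem in the negative. Suppose that $\beta_1<\beta_2$ and that $\beta_3$ is large. Our first theorem says that the process clusters from any translation invariant initial law. The second one bounds the number of flips for an arbitrary initial configuration, and shows that every invariant measure, translation invariant or not, is a convex combination of $\mu_1$, $\mu_2$ and $\mu_3$. We know of no earlier result that excludes coexistence for any positive rates in dimension $d\ge2$. The degenerate case $\beta_1=0$ is the chase-escape model \cite{Kordzakhia,DJT}, in which a site flips at most twice. Durrett also asks, as a weaker goal, whether coexistence holds for \emph{some} rates. We do not decide that question. Our lower bound on $\beta_3$ is very large, so there is no conflict with the simulations.

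Part of the proof resembles the work of Pent\'on Machado \cite{PM} on the contact process with two types of particles and priority. She shows that a type which persists in its favorable region must occupy an \emph{expanding point}. Such a point generates a barrier whose occupied sites have a known type, whatever happens elsewhere, and the type is handed over where two barriers cross. Expanding points and their barriers originate in \cite{MS,AMPV}, and a related cone construction is used in \cite{MBV}.

Here type $2$ plays a similar role. We prove that a particle of type $2$ whose progeny lives for a long time is expanding: with high probability, a ball around it of almost the largest possible radius becomes entirely of type $2$. In our setting the barrier then works against the type that built it, because type $3$ runs through it and through every barrier that it overlaps. A few particles of type $2$ do escape, when type $1$ cuts them off from their pursuers. But they are left next to a large region of type $3$, which recedes more slowly than they spread, so they are caught again.

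Unlike in \cite{PM}, there is no region where type $2$ has priority, and being expanding depends on the configuration and not only on the Harris graph. We therefore replace the comparison with oriented percolation by an induction on scales that tolerates one bad time interval at each scale. This is a standard multiscale device; see for instance \cite{Gacs}.

Section \ref{sec:prelim} contains the construction of the process and the two theorems. In Section \ref{sec:tools} we estimate the growth of a single type and describe how a ball of type $2$ is invaded. In Subsection \ref{sec:expanding} we prove that surviving points are expanding, and in Subsection \ref{sec:thm1} we deduce Theorem \ref{thm:cluster}. Theorem \ref{thm:invariant} is proved in Section \ref{sec:thm2}.

\section{Preliminaries and statement of the theorems}\label{sec:prelim}
\noindent\textbf{Notation.} Types are taken modulo $3$, so that type $i$ invades type $i-1$. A set of sites is \emph{of type $i$} at time $t$ if $\zeta_t\equiv i$ on it, and it is \emph{monochromatic} if it is of type $i$ for some $i$. We write $|F|$ for the cardinality of $F$, and $\partial F$ for the set of sites outside $F$ with a neighbor in $F$. The letters $c$ and $C$ denote positive constants that may change from line to line.

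\medskip
\noindent\textbf{The Harris construction.} For each type $i$ and each ordered pair $(x,y)$ of neighbors, take an independent Poisson process of rate $\beta_i$. Its points are the \emph{$i$-arrows} from $x$ to $y$. At such an arrow, $y$ becomes of type $i$ if $x$ has type $i$ and $y$ has type $i-1$, and otherwise nothing happens. Let $\cF_t$ be generated by $\zeta_0$ and the arrows up to time $t$.

An \emph{$i$-path} from $(x,s)$ to $(y,t)$ is a right-continuous step function $\gamma:[s,t]\to\Z^d$, with $\gamma(s)=x$ and $\gamma(t)=y$, that jumps only along $i$-arrows. It is an \emph{$i$-lineage} if in addition $\zeta_u(\gamma(u))=i$ for all $u\in[s,t]$.

A \emph{walk} is a sequence of sites $z_0,\dots,z_N$ in which consecutive sites are neighbors. Given a time $s_0$, its \emph{relay times} are defined by letting $s_n$ be the time of the first $3$-arrow from $z_{n-1}$ to $z_n$ after $s_{n-1}$. We also set $s_{N+1}=s_N$. If $s_0$ is a stopping time and the walk is $\cF_{s_0}$-measurable then, given $\cF_{s_0}$, the increments $s_n-s_{n-1}$, $1\le n\le N$, are independent exponential variables of rate $\beta_3$.

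\begin{lemma}\label{lem:basic}
\begin{itemize}
\item[(i)] The probability that, within a given time interval of length $t$, some $i$-path with at least $k$ jumps starts at a given site is at most $(e|\cN|\beta_it/k)^k$. The same holds for paths that end at a given site.
\item[(ii)] Almost surely, whenever $\zeta_t(y)=i$ and $s\le t$, there is an $i$-lineage from time $s$ to $(y,t)$.
\item[(iii)] Suppose that $z_0$ has type $3$ at time $s_0$ and that, for each $n\le N$, the site $z_n$ never has type $1$ during $[s_0,s_{n+1}]$. Then $z_n$ has type $3$ at time $s_n$ for each $n\le N$.
\end{itemize}
\end{lemma}
\begin{proof}
The expected number of sequences of $k$ arrows that form a path as in (i) is $(|\cN|\beta_it)^k/k!$, which gives (i). For (ii), go back to the last time at which $y$ became of type $i$, cross the arrow that caused this flip, and repeat. By (i), time $s$ is reached after finitely many steps. Item (iii) follows by induction on $n$, because a site of type $3$ can only flip to type $1$.
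\end{proof}

\noindent\textbf{The rates.} Fix $d\ge1$, the set $\cN$ and a number $b\in(0,1)$. We will produce a finite constant $A=A(d,\cN,b)$ for which the next two theorems hold under the condition
\begin{equation}\label{eq:rates}
0<\beta_1\le b\,\beta_2\qquad\text{and}\qquad \beta_3\ge A\,\beta_2 .
\end{equation}
This set of rates has nonempty interior. Let $N_t(x)$ be the number of flips of the site $x$ during $[0,t]$.

\begin{theorem}\label{thm:cluster}
Assume \eqref{eq:rates}. If the law of $\zeta_0$ is translation invariant, then
$$\lim_{t\to\infty}\pr(\zeta_t(x)\ne\zeta_t(y))=0\qquad\text{for all }x,y\in\Z^d.$$
\end{theorem}

\begin{theorem}\label{thm:invariant}
Assume \eqref{eq:rates}. There are $\alpha>0$ and $C<\infty$ such that, for every initial configuration,
$$\E N_t(x)\le Ct^{1-\alpha}\qquad\text{for all }x\in\Z^d\text{ and }t\ge1.$$
The invariant measures are exactly the convex combinations of $\mu_1$, $\mu_2$ and $\mu_3$. In particular, there is no coexistence.
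\end{theorem}

After a change of time scale, we assume from now on that $\beta_2=1$, $\beta_1\le b$ and $\beta_3\ge1$. We fix
\begin{equation}\label{eq:constants}
\delta=\min\Big\{\frac{1-b}{20},\frac{1}{100\cdot17^{d}}\Big\},\qquad \theta=1-\delta,\qquad \kappa=\frac{\delta}{20}.
\end{equation}
Until the end of Subsection \ref{sec:expanding}, all constants, and the meaning of ``large'', depend only on $d$, $\cN$ and $b$. It is important that they do not depend on $\beta_3$.

\section{Richardson's growth model and the invasion of a ball of type $2$}\label{sec:tools}
Let $D_i(x,s;t)$ be the set of sites $y$ such that some $i$-path goes from $(x,s)$ to $(y,s+t)$. This set increases with $t$, and $D_t=D_2(0,0;t)$ is Richardson's growth model \cite{Richardson}. The set $D_i(x,s;t)$ has the law of $x+D_{\beta_it}$. By time reversal, so does the set of starting sites of the $i$-paths that go from time $s$ to $(x,s+t)$.

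For nearest neighbors the next estimate is classical; see \cite{Richardson,GK}. To cover every $\cN$ we include a proof, which uses the martingale of Aldous \cite{Aldous}.

\begin{lemma}\label{lem:shape}
There is a norm $\|\cdot\|$ on $\mathbb R^d$, invariant under changes of sign of the coordinates, with the following property. Put $B(x,r)=\{y\in\Z^d:\|y-x\|\le r\}$. For each $\epsilon\in(0,1)$ there are $c_\epsilon,C_\epsilon>0$ such that, for all $t\ge0$,
$$
\pr\big(B(0,(1-\epsilon)t)\subset D_t\subset B(0,(1+\epsilon)t)\big)\ge1-C_\epsilon e^{-c_\epsilon t}.
$$
\end{lemma}
\begin{proof}
Let $H_y=\inf\{t:y\in D_t\}$ and $h(y)=\E H_y$. The function $h$ is subadditive and invariant under changes of sign. It satisfies $c|y|_1\le h(y)\le|y|_1$, the lower bound being a consequence of Lemma \ref{lem:basic}(i). Hence $\|y\|=\lim_n h(ny)/n$ extends to a norm, and $h(y)=\|y\|+o(|y|_1)$.

Fix $y$, and let $h_F$ be the mean time needed to reach $y$ when the growth starts from the finite set $F$. For $z\in\partial F$ we have $0\le h_F-h_{F\cup\{z\}}\le1$, since one can wait for an arrow from $F$ to $z$. If $y\notin F$, the sum of these differences, weighted by the jump rates, equals $1$. As $e^s\le1+s+s^2$ for $|s|\le1$, the process
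$$\exp\{\lambda(h(y)-h_{D_t})-(\lambda+\lambda^2)t\},$$
stopped at $H_y$, is a supermartingale whenever $|\lambda|\le1$. Thus $\E\exp\{\lambda h(y)-(\lambda+\lambda^2)H_y\}\le1$. Using both signs, we get for $0<\lambda<1$
$$
\pr(H_y\le t)\le e^{(\lambda+\lambda^2)t-\lambda h(y)},\qquad
\pr(H_y>t)\le e^{\lambda h(y)-(\lambda-\lambda^2)t}.
$$
Take $\lambda=\epsilon/4$ and $t$ large. The first bound is at most $e^{-\lambda^2t}$ if $\|y\|>(1+\epsilon)t$, and the second one is at most $e^{-\lambda^2t}$ if $\|y\|\le(1-\epsilon)t$. By Lemma \ref{lem:basic}(i), $D_t\subset B(0,Ct)$ outside an event of probability $Ce^{-t}$. A union bound over $y\in B(0,Ct)$ finishes the proof.
\end{proof}

All balls below refer to this norm, and a ball of negative radius is empty. Every point of $\mathbb R^d$ is within a bounded distance of a site. We also need walks that move steadily towards the center of a ball.

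\begin{lemma}\label{lem:walk}
There are $c_1,c_2>0$ such that every $y\in\Z^d$ is joined to the origin by a walk $y=y_0,\dots,y_N=0$ with $N\le\|y\|/c_1$ and
$$\|y_n\|\le\|y\|-(c_1n-c_2)^+\qquad\text{for all }n\le N.$$
\end{lemma}
\begin{proof}
Let $N=|y|_1$. Follow the segment from $y$ to $0$, lowering the absolute value of one coordinate by $1$ at each step, so that $\|y_n-(1-n/N)y\|\le c_2$. By convexity and invariance under changes of sign, $\|y_n\|$ does not increase. Also $\|y_n\|\le\|y\|-n\|y\|/N+c_2$, and $\|y\|/N\ge c_1$ by the equivalence of norms.
\end{proof}

For a site $x$ and a time $u$, put
$$\sigma(x,u)=\inf\{t\ge u:\zeta_t(x)\ne2\}\in[u,\infty].$$

\begin{definition}\label{def:block}
The triple $(x,r,u)$ is a \emph{block} if $B(x,r)$ is of type $2$ at time $u$. Its \emph{core} is $B(x,r-\sqrt r)$. Write $\sigma=\sigma(x,u)$. The block is \emph{regular} if:
\begin{itemize}
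\item[(R1)] the core is of type $2$ at all times $t$ with $u\le t<\sigma-\kappa r$;
\item[(R2)] when $\sigma<\infty$, the ball $B(x,\theta r-b(t-\sigma))$ is of type $3$ at time $t$, for every $t\in[\sigma+\kappa r,\sigma+2r]$.
\end{itemize}
\end{definition}

Thus a regular block stays essentially intact for some time, and then turns to type $3$ almost at once.

\begin{proposition}\label{prop:regular}
There are $A_1$ and $r_0$ such that, for $\beta_3\ge A_1$, $r\ge r_0$, every initial configuration and all $x$ and $u$,
$$\pr\big((x,r,u)\text{ is a block and is not regular}\big)\le\exp(-r^{1/5}).$$
\end{proposition}
\begin{proof}
By the Markov property we may take $x=0$ and $u=0$, and assume that $B(0,r)$ is initially of type $2$. Let $m=\lfloor r^{1/4}\rfloor$. For $0\le j\le m$, put $B_j=B(0,r-jm)$ and let $\tau_j$ be the first time at which $B_j$ is not of type $2$. Then $\tau_0\le\dots\le\tau_m\le\sigma$, and $B_m$ contains the core. In particular, the block is regular if $\tau_m=\infty$.

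If $\tau_j<\infty$, then at time $\tau_j$ one site $Y_j\in B_j$ has type $3$ and the rest of $B_j$ has type $2$. Lemma \ref{lem:basic}(ii) gives
\begin{equation}\label{eq:entrance}
\{z\in B_j:\zeta_{\tau_j+s}(z)=1\text{ for some }s\in[0,t]\}\subset\bigcup_{w\in\partial B_j}D_1(w,\tau_j;t).
\end{equation}
Below, $\eta>0$ is a small constant, and $A_1$ is chosen after $\eta$.

\smallskip
\emph{Step 1: some layer is crossed quickly.} We show that, for $j<m$,
\begin{equation}\label{eq:trial}
\pr(\tau_{j+1}\le\tau_j+m/2\mid\cF_{\tau_j})\ge1/2\qquad\text{on }\{\tau_j<\infty\}.
\end{equation}
Let $(y_n)$ be the walk of Lemma \ref{lem:walk} from $Y_j$ to $0$. A path from $\partial B_j$ to $y_n$ makes at least one jump and covers a distance of at least $c_1n-c_2$. So it makes at least $k_n=\lceil c_3(n+1)\rceil$ jumps, for a constant $c_3>0$. By \eqref{eq:entrance} and Lemma \ref{lem:basic}(i), the conditional probability that some $y_n$ has type $1$ at some time in $[\tau_j,\tau_j+\eta(n+1)]$ is at most
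$$\sum_{n\ge0}(e|\cN|\eta/c_3)^{k_n}\le1/4,$$
if $\eta$ is small. Let $s_n$ be the relay times of this walk, started at $\tau_j$. By the strong law of large numbers, if $A_1$ is large then $s_n\le\tau_j+\eta n$ for all $n$, with conditional probability at least $3/4$.

Hence Lemma \ref{lem:basic}(iii) applies with conditional probability at least $1/2$, and then each $y_n$ has been of type $3$ by time $\tau_j+\eta n$. The walk enters $B_{j+1}$ after at most $1+(m+c_2)/c_1$ steps. For $\eta$ small this proves \eqref{eq:trial}. Iterating,
\begin{equation}\label{eq:notrial}
\pr(\tau_m<\infty;\ \tau_{j+1}>\tau_j+m/2\text{ for all }j<m)\le2^{-m}.
\end{equation}

\emph{Step 2: two likely events.} Put $b'=b+\delta/8<1$. For each $j$ with $\tau_j<\infty$, consider the following conditions.
\begin{itemize}
\item[(a)] $D_1(w,\tau_j;t)\subset B(w,b't)$ for all $w\in\partial B_j$ and $t\in[m/2,3r]$.
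\item[(b)] For every $z\in B(0,r)$, take the walk that goes from $Y_j$ to $0$ as in Lemma \ref{lem:walk}, and then from $0$ to $z$ by the reversal of such a walk. Its relay times, started at $\tau_j$, satisfy $s_n\le\tau_j+\eta(n+m)$ for all $n$.
\end{itemize}
By the strong Markov property and Lemma \ref{lem:shape}, applied at integer values of $t$, condition (a) fails with probability at most $Cr^{d}e^{-cm}$. If $A_1\ge2/\eta$, Chernoff's bound shows that the inequality in (b) fails for given $z$ and $n$ with probability at most $2^ne^{-n-m}$. So (b) fails with probability at most $Cr^de^{-m}$.

Together with \eqref{eq:notrial}, this shows that for $r$ large the following holds outside an event of probability $\exp(-r^{1/5})$. Either $\tau_m=\infty$, or there is $j<m$ such that $\tau_{j+1}\le\tau_j+m/2<\infty$, (a) holds for $j$, and (b) holds for $j+1$.

\smallskip
\emph{Step 3: regularity.} Fix such a $j$. By (a) and \eqref{eq:entrance}, for $t\in[m/2,3r]$,
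\begin{equation}\label{eq:noones}
\text{no site of }B(0,r-jm-b't)\text{ has type $1$ during }[\tau_j,\tau_j+t].
\end{equation}
Let $z\in B(0,\theta r)$ and consider the walk of (b) from $Y_{j+1}$ to $z$. It has at most $2r/c_1$ steps, and $s_{n+1}\le\tau_j+t_n$, where $t_n=m/2+\eta(n+1+m)$. For $\eta$ small and $r$ large we have, along the whole walk,
$$t_n\le\kappa r\qquad\text{and}\qquad t_n\le m+(c_1n-c_2)^+ .$$
On the way to $0$, the $n$-th site has norm at most $r-(j+1)m-(c_1n-c_2)^+\le r-jm-t_n$. On the way from $0$ to $z$, it has norm at most $\theta r\le r-jm-\kappa r$. By \eqref{eq:noones}, Lemma \ref{lem:basic}(iii) applies, and $z$ has type $3$ at some time in $[\tau_j,\tau_j+\kappa r]$.

Taking $z=0$ we find
$$\tau_j\le\tau_m\le\sigma\le\tau_j+\kappa r,$$
which gives (R1). Now let $t\in[\sigma+\kappa r,\sigma+2r]$. Then $t-\tau_j\in[\kappa r,3r]$ and
$$
r-jm-b'(t-\tau_j)\ge r-\sqrt r-b(t-\sigma)-\frac{\delta r}{4}-\kappa r\ge\theta r-b(t-\sigma).
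$$
So each site of $B(0,\theta r-b(t-\sigma))$ has type $3$ at some time in $[\tau_j,t]$ and, by \eqref{eq:noones}, never has type $1$ in that interval. This gives (R2).
\end{proof}

The next statement describes how the invasion is handed over from one block to another.

\begin{corollary}\label{cor:transfer}
Let $(x,r,u)$ and $(x',r',u')$ be regular blocks with $u\le u'\le u+2r$. If the ball $B(x,(1-2\delta)r-b(u'-u))$ meets the core of $(x',r',u')$, then
$$\sigma(x',u')\le\sigma(x,u)+\kappa(r+r').$$
\end{corollary}
\begin{proof}
Let $z$ be a common site. We may assume that $\sigma=\sigma(x,u)$ is finite. Put $t=\max\{u',\sigma+\kappa r\}$. Then $\kappa r\le t-\sigma\le\max\{u'-u,\kappa r\}\le2r$, so $z$ has type $3$ at time $t$ by (R2). Since $z$ has type $2$ at time $u'$, we must have $t=\sigma+\kappa r>u'$. Property (R1) of the second block now gives $t\ge\sigma(x',u')-\kappa r'$.
\end{proof}

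\section{Expanding points and clustering}\label{sec:main}
Subsection \ref{sec:expanding} contains Proposition \ref{prop:key}, on which both theorems rest and in which the constant $A$ is chosen. In Subsection \ref{sec:thm1} we use it to find large monochromatic balls at a fixed time.

\subsection{Surviving points are expanding}\label{sec:expanding}
For a positive integer $L$, let
$$T(L)=\lceil\theta L\rceil\qquad\text{and}\qquad\rho(L)=\lfloor\theta^2L+L^{9/10}\rfloor .$$
For $L$ large we have $\theta^2L\le\rho(L)-\sqrt{\rho(L)}$ and $\rho(L)\le(1-\delta/2)T(L)$. The term $L^{9/10}$ will absorb the losses in the passage from one scale to the next.

\begin{definition}
A point $(x,s)\in\Z^d\times[0,\infty)$ is \emph{$L$-surviving} if there is a $2$-lineage from $(x,s)$ to time $s+L$. It is \emph{$L$-expanding} if $(x,\rho(L),s+T(L))$ is a block. It is \emph{$L$-bad} if it is $L$-surviving and not $L$-expanding.
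\end{definition}

Let $p(L)$ be the supremum, over all initial configurations, of the probability that $(0,0)$ is $L$-bad. The event that $(x,s)$ is $L$-bad belongs to $\cF_{s+L}$, and its conditional probability given $\cF_s$ is at most $p(L)$.

\begin{proposition}\label{prop:key}
There are $A\ge A_1$ and $L_0$ such that, if $\beta_3\ge A$, then
\begin{equation}\label{eq:key}
p(L)\le\exp\{-(\log L)^{3/2}\}\qquad\text{for all }L\ge L_0.
\end{equation}
\end{proposition}

The proof uses two lemmas. The first one treats a fixed scale, and the second one is the induction step.

\begin{lemma}\label{lem:base}
For $L$ large, $p(L)\le Ce^{-cL}+CL^d\beta_3^{-1/2}$.
\end{lemma}
\begin{proof}
We may assume that $\zeta_0(0)=2$. Let $\Lambda=B(0,2L)$. By Lemma \ref{lem:shape}, outside an event of probability $Ce^{-cL}$,
\begin{equation}\label{eq:basegrowth}
D_L\subset\Lambda\qquad\text{and}\qquad B(0,\rho(L))\subset D_{T(L)}.
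\end{equation}
Let $K_t$ be the connected component of the origin in $\{x\in\Lambda:\zeta_t(x)=2\}$. Let $\tau\ge0$ be the first time $t$ at which a site of $K_t$ has a neighbor of type $3$. On $[0,\tau]$ the set $K_t$ can only grow, and every $2$-arrow from it to a site of $\Lambda$ leaves that site in $K_t$. Therefore, under \eqref{eq:basegrowth}, $D_t\subset K_t$ for $t\le\min\{\tau,L\}$. If moreover $\tau>T(L)$, then $(0,0)$ is $L$-expanding.

Suppose now that $\tau\le T(L)$. Choose a walk of at most $2|\Lambda|$ steps that starts at a neighbor of $K_\tau$ of type $3$, then stays in $K_\tau$, and visits all of its sites. Given $\cF_\tau$, outside an event of probability $CL^d\beta_3^{-1/2}$, both of the following hold:
\begin{itemize}
\item no $1$-arrow and no $2$-arrow ends in $\Lambda\cup\partial\Lambda$ during $(\tau,\tau+\beta_3^{-1/2}]$;
\item all relay times of the walk, started at $\tau$, are at most $\tau+\beta_3^{-1/2}$.
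\end{itemize}
In that case $K_\tau$ is of type $3$ at time $\tau+\beta_3^{-1/2}\le L$. Under \eqref{eq:basegrowth}, every $2$-path from $(0,0)$ is still in $K_\tau$ at that time. So $(0,0)$ is not $L$-surviving.
\end{proof}

\begin{lemma}\label{lem:step}
Let $\beta_3\ge A_1$. For $L$ large and $\ell=\lceil L^{2/3}\rceil$,
$$p(L)\le CL^{2d+2}\,p(\ell)^2+\exp(-L^{1/10}).$$
\end{lemma}
\begin{proof}
Let $\Lambda=B(0,3L)$. Call an integer $s\in[0,L]$ a \emph{bad time} if $(x,s)$ is $\ell$-bad for some $x\in\Lambda$, and a \emph{good time} otherwise. Let $V$ be the event on which:
\begin{itemize}
\item[(V1)] any two bad times differ by less than $\ell$;
\item[(V2)] every block $(x,r,u)$ with $x\in\Lambda$ and integers $r\in[\ell/2,L]$, $u\in[0,L]$ is regular;
\item[(V3)] $D_2(x,s;t)\subset B(x,(1+\delta)t)$ for all $x\in\Lambda$ and integers $s\in[0,L]$, $t\in[\ell/5,L]$.
\end{itemize}
By the Markov property, (V1) fails with probability at most $(L+1)^2|\Lambda|^2p(\ell)^2$. By Proposition \ref{prop:regular} and Lemma \ref{lem:shape}, the probability that (V2) or (V3) fails is at most $\exp(-L^{1/10})$. It is thus enough to show that $(0,0)$ is not $L$-bad on $V$. The rest of the argument is deterministic.

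Assume that $V$ occurs and that $\gamma$ is a $2$-lineage from $(0,0)$ to time $L$. By (V3), it stays in $B(0,(1+\delta)L)$. Write $\rho=\rho(\ell)$ and $T=T(\ell)$. For each good time $s\le L-\ell$, the point $(\gamma(s),s)$ is $\ell$-surviving, so $(\gamma(s),\rho,s+T)$ is a regular block. For these $s$ we put
$$\sigma_s=\sigma(\gamma(s),s+T)\ge s+T.$$
The first claim says that type $3$ follows the lineage through these blocks much faster than they are created.

\begin{claim}\label{cl:chain}
Let $s\le s'\le L-\ell$ be integers, and suppose that all integers in $[s,s']$ are good times. Then
\begin{equation}\label{eq:chain}
\sigma_{s'}\le\sigma_s+10\kappa(s'-s)+2\kappa\ell,
\end{equation}
and consequently
\begin{equation}\label{eq:late}
\sigma_s\ge s+(1-10\kappa)(s'-s).
\end{equation}
\end{claim}
\begin{proof}[Proof of the claim]
Suppose first that $s'-s\le\ell/4$. By (V3),
$$\|\gamma(s')-\gamma(s)\|\le(1+\delta)\ell/4\le(1-2\delta)\rho-b(s'-s).$$
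Corollary \ref{cor:transfer}, with the common site $\gamma(s')$, gives $\sigma_{s'}\le\sigma_s+2\kappa\ell$. In general, at most $5(s'-s)/\ell+1$ such steps lead from $s$ to $s'$, and \eqref{eq:chain} follows. Since $\sigma_{s'}\ge s'+T\ge s'+2\kappa\ell$, we obtain \eqref{eq:late}.
\end{proof}

The second claim says that a block keeps growing for as long as it is not invaded. Put $g=2\lceil\sqrt L\rceil$ and $v=(\rho-g)/T$. Since $g=O(\ell^{3/4})$, for $L$ large
\begin{equation}\label{eq:speed}
\theta+\tfrac12\ell^{-1/10}\le v\le1.
\end{equation}

\begin{claim}\label{cl:growth}
Let $s\le L-\ell$ be a good time, and let $w\ge T$ be an integer such that $s+w\le L$ and $\sigma_s>s+(1+\kappa)w+\ell$. Then $B(\gamma(s),vw-3\ell)$ is of type $2$ at time $s+w$.
\end{claim}
\begin{proof}[Proof of the claim]
Let $x=\gamma(s)$, $n=\lfloor w/T\rfloor$ and $u_k=s+kT$ for $1\le k\le n$. Define $r_1=\rho$ and
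$$
r_{k+1}=\begin{cases}r_k+\rho-g&\text{if $u_k$ is a good time},\\ r_k-g&\text{if $u_k$ is a bad time}.\end{cases}
$$
As $2T>\ell$, (V1) shows that at most two of the $u_k$ are bad. Hence
$$\ell/2\le\rho-2g\le r_k\le w\qquad\text{and}\qquad r_k-g\ge k(\rho-g)-2\rho .$$

We check by induction that $(x,r_k,u_k)$ is a block for $k\le n$. This is true for $k=1$. Suppose that it is true for $k$. The block is regular by (V2), and $\sigma(x,u_k)=\sigma_s>u_k+\ell+\kappa r_k$. By (R1),
\begin{equation}\label{eq:stays}
B(x,r_k-\sqrt L)\text{ is of type $2$ throughout }[u_k,u_k+\ell].
\end{equation}
If $u_k$ is bad, this already gives the statement for $k+1$. Suppose that $u_k$ is good. For every $z$ in the ball \eqref{eq:stays}, the constant path shows that $(z,u_k)$ is $\ell$-surviving. Since $z\in\Lambda$, this point is $\ell$-expanding. So all the balls $B(z,\rho)$ are of type $2$ at time $u_k+T$, and their union contains $B(x,r_k+\rho-g)$. This completes the induction.

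Finally, $s+w\in[u_n,u_n+\ell]$ and $r_n-g\ge(w/T-1)(\rho-g)-2\rho\ge vw-3\ell$. The claim follows from \eqref{eq:stays} with $k=n$.
\end{proof}

Put $M=\lceil L^{5/6}\rceil$, so that $\ell=o(M)$ and $M=o(L)$. The third claim shows that one interval of bad times is not enough for the lineage to escape.

\begin{claim}\label{cl:bridge}
There is a good time $s_0\in\{0,2M\}$ with $\sigma_{s_0}\ge(1-11\kappa)L$.
\end{claim}
\begin{proof}[Proof of the claim]
Let $a$ be the first bad time, with $a=\infty$ if there is none. All bad times lie in $[a,a+\ell)$. If $a>L-3M$, take $s_0=0$ and apply \eqref{eq:late} to $[0,L-3M]$. If $a\le M$, take $s_0=2M$ and apply \eqref{eq:late} to $[2M,L-\ell]$.

It remains to treat $M<a\le L-3M$. Put $s=a-1-M$ and $s'=a+\ell$. There are no bad times in $[0,s+M]$ or in $[s',L-\ell]$, and $s'+M\le L-\ell$. By \eqref{eq:late},
$$\sigma_s\ge s+(1-10\kappa)M\qquad\text{and}\qquad\sigma_{s'}\ge s'+(1-10\kappa)M.$$
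Let $w=\lfloor\theta M\rfloor$ and $r=\lceil(1-3\delta)M\rceil$. Since $\delta=20\kappa$, we have $(1+\kappa)w+\ell<(1-10\kappa)M$. Also $r\le vw-3\ell$ by \eqref{eq:speed}. Claim \ref{cl:growth} and (V2) show that
$$(\gamma(s),r,s+w)\qquad\text{and}\qquad(\gamma(s'),r,s'+w)$$
are regular blocks. Moreover, $\sigma(\gamma(s),s+w)=\sigma_s$ and $\sigma(\gamma(s'),s'+w)=\sigma_{s'}$.

We verify the hypotheses of Corollary \ref{cor:transfer} for these two blocks. We have $s'-s\le(1+\delta/2)M\le2r$, and so $\|\gamma(s')-\gamma(s)\|\le(1+2\delta)M$ by (V3). Let $z$ be a site nearest to $\gamma(s)+7\delta(\gamma(s')-\gamma(s))$. Then
$$\|z-\gamma(s')\|\le(1-4\delta)M\le r-\sqrt r,$$
and, because $1-b\ge20\delta$,
\begin{equation}\label{eq:overlap}
\|z-\gamma(s)\|\le8\delta M\le(1-b-6\delta)M\le(1-2\delta)r-b(s'-s).
\end{equation}
The corollary gives $\sigma_{s'}\le\sigma_s+M$. Combining this with \eqref{eq:chain} on $[0,s]$ and on $[s',L-\ell]$, we get
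$$L-\ell\le\sigma_{L-\ell}\le\sigma_0+10\kappa L+4\kappa\ell+M.$$
So the claim holds with $s_0=0$.
\end{proof}

We can now finish the proof of the lemma. Apply Claim \ref{cl:growth} with $s=s_0$ and $w=T(L)-s_0$. This is allowed because $(1+\kappa)T(L)+\ell<(1-11\kappa)L$. By (V3), $\|\gamma(s_0)\|\le3M$. Hence, at time $T(L)$, the ball centered at the origin with radius
$$
v(T(L)-2M)-3\ell-3M\ \ge\ \theta^2L+\tfrac{\theta}{2}L\ell^{-1/10}-6M
$$
is of type $2$. Here $L\ell^{-1/10}$ is of order $L^{14/15}$, which dominates both $M$ and $L^{9/10}$. The radius therefore exceeds $\rho(L)$, and $(0,0)$ is $L$-expanding.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $q(L)$ denote the right-hand side of \eqref{eq:key}. Since $2(2/3)^{3/2}>1$, we can fix $L_0$ so large that, for all $L\ge L_0$, both lemmas apply, the first term in Lemma \ref{lem:base} is at most $q(L)/2$, and
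$$CL^{2d+2}\,q(\lceil L^{2/3}\rceil)^2+\exp(-L^{1/10})\le q(L).$$
This choice does not depend on $\beta_3\ge A_1$. Next take $A\ge A_1$ so large that, for $\beta_3\ge A$ and $L_0\le L\le L_0^2$, the second term in Lemma \ref{lem:base} is at most $q(L)/2$. Then \eqref{eq:key} holds in this range. For $L>L_0^2$ we have $L_0\le\lceil L^{2/3}\rceil<L$, and \eqref{eq:key} follows from Lemma \ref{lem:step} by induction.
\end{proof}

\begin{remark}
The essential use of $\beta_1<\beta_2$ is in \eqref{eq:overlap}. It guarantees that the ball grown after the bad times reaches what is left of the ball grown before them. Our argument gives no information when $\beta_2\le\beta_1$ and $\beta_3$ is large.
\end{remark}

\subsection{Proof of Theorem \ref{thm:cluster}}\label{sec:thm1}
From now on the rates are fixed and satisfy \eqref{eq:rates}, with $A$ as in Proposition \ref{prop:key}. Constants may depend on them. Let $c_*=\delta\beta_1/2$, and let $\mathcal M_L$ be the set of configurations in which $B(z,c_*L)$ is monochromatic for some $z\in B(0,4L)$.

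\begin{lemma}\label{lem:ball}
Let $t_L=L+\lceil\delta L\rceil$. There are numbers $\epsilon_L\to0$ such that $\pr(\zeta_t\notin\mathcal M_L)\le\epsilon_L$ for every initial configuration and every $t\ge t_L$.
\end{lemma}
\begin{proof}
By the Markov property we may take $t=t_L$. Put $s_1=\delta L$, $s_3=\delta L/\beta_3$ and $r_i=\beta_is_i$, so that $2c_*L\le r_i\le\delta L$ for $i=1,3$. By Proposition \ref{prop:key} and Lemma \ref{lem:shape}, with probability tending to $1$ uniformly in the initial configuration, the following hold for every $z\in B(0,4L)$:
\begin{itemize}
\item[(a)] $(z,0)$ is not $L$-bad;
\item[(b)] every $2$-path from time $0$ to $(z,t_L)$ starts in $B(z,2L)$, and every $1$-path from time $T(L)$ to $(z,t_L)$ starts in $B(z,L/4)$;
\item[(c)] for $i=1,3$, we have $B(z,r_i/2)\subset D_i(z,t_L-s_i;s_i)\subset B(z,2r_i)$, and every $i$-path from time $t_L-s_i$ to $(z,t_L)$ starts in $B(z,2r_i)$.
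\end{itemize}

Assume (a)--(c). We first find $y\in B(0,3L)$ and $i\in\{1,3\}$ such that
\begin{equation}\label{eq:missing}
\text{type $i+1$ is absent from $B(y,L/2)$ throughout }[L,t_L].
\end{equation}
If type $2$ is absent from $B(0,L)$ throughout this interval, take $y=0$ and $i=1$. Otherwise, Lemma \ref{lem:basic}(ii) and (b) give an $L$-surviving point $(y,0)$ with $y\in B(0,3L)$. By (a), the ball $B(y,\rho(L))$ is of type $2$ at time $T(L)$. It contains $B(y,3L/4)$, so by (b) no $1$-lineage reaches $B(y,L/2)$ during $[T(L),t_L]$. Thus \eqref{eq:missing} holds with $i=3$.

Suppose that some $z\in B(y,3r_i)$ has type $i$ at time $t_L-s_i$. By (c), the $i$-paths from this point stay in $B(y,L/2)$ until time $t_L$. By \eqref{eq:missing}, every site they reach takes type $i$ and keeps it. So $B(z,r_i/2)$ is of type $i$ at time $t_L$. If there is no such $z$, then (c) shows that no site of $B(y,r_i)$ has type $i$ at time $t_L$, and this ball is of type $i-1$. In both cases $\zeta_{t_L}\in\mathcal M_L$.
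\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cluster}]
Let $\nu$ be a weak limit of the law of $\zeta_t$ along a sequence of times tending to infinity. It is translation invariant. Since $\mathcal M_L$ depends on finitely many sites, Lemma \ref{lem:ball} gives $\nu(\mathcal M_L^c)\le\epsilon_L$.

Let $\nu'$ be the restriction of $\nu$ to the nonconstant configurations, which is again translation invariant. For $L$ large there is a family of at most $C$ balls of radius $c_*L/2$, with $C$ independent of $L$, such that each ball $B(z,c_*L)$ with $z\in B(0,4L)$ contains one of them. Hence the total mass of $\nu'$ is at most
$$\epsilon_L+C\,\nu'\big(B(0,c_*L/2)\text{ is monochromatic}\big).$$
As $L\to\infty$, the event on the right decreases to the set of constant configurations. So $\nu'=0$. Every limit point is therefore a convex combination of $\mu_1,\mu_2,\mu_3$, and the theorem follows by compactness.
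\end{proof}

\section{Proof of Theorem \ref{thm:invariant}}\label{sec:thm2}
Without translation invariance, a monochromatic ball far from the origin says nothing about the origin itself. We must rule out that waves of type $2$ keep arriving there from different directions. The next lemma does this by a packing argument: each wave leaves behind a large ball of type $3$, which the following waves have to avoid.

\begin{lemma}\label{lem:gap}
For $L$ large and every initial configuration, with probability at least $1-L^{-4}$ there is a closed subinterval of $[0,2L]$ of length $\delta L$ in which the origin does not flip.
\end{lemma}
\begin{proof}
Let $L'=\lceil10\delta L\rceil$. By Propositions \ref{prop:regular} and \ref{prop:key} and Lemma \ref{lem:shape}, the following hold with probability at least $1-L^{-4}$, simultaneously for all $x\in B(0,2L)$ and all integers $s\in[0,2L]$:
\begin{itemize}
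\item[(a)] $(x,s)$ is neither $L$-bad nor $L'$-bad;
\item[(b)] every block $(x,r,s)$ with $r\in\{\rho(L),\rho(L')\}$ is regular;
\item[(c)] every $2$-path from time $s$ to $(0,s+L+1)$ starts in $B(0,(1+\delta)L)$.
\end{itemize}
Assume (a)--(c), and suppose that the origin flips in every closed subinterval of $[0,2L]$ of length $\delta L$. We derive a contradiction.Every subinterval of length $4\delta L$ contains three consecutive flips, and hence a time at which the origin has type $2$. Let $n=17^d$ and choose such times
$$t_j\in[L+20j\delta L,\ L+(20j+4)\delta L],\qquad j=0,\dots,n.$$
By \eqref{eq:constants}, they all lie in $[L,5L/4]$. Put $s_j=\lfloor t_j\rfloor-L$. By Lemma \ref{lem:basic}(ii), a $2$-lineage joins some point $(y_j,s_j)$ to $(0,t_j)$, and $\|y_j\|\le(1+\delta)L$ by (c). This point is $L$-surviving. Setting $u_j=s_j+T(L)$, we see from (a) and (b) that $(y_j,\rho(L),u_j)$ is a regular block.

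We first show that
\begin{equation}\label{eq:early}
\sigma(y_j,u_j)\le u_j+12\delta L .
\end{equation}
Suppose not. The core of the block has radius at least $(1-2\delta)L$, so it contains a site $z$ with $\|z\|\le4\delta L$. By (R1), $z$ has type $2$ throughout $[u_j,u_j+(12\delta-\kappa)L]$. In particular $(z,u_j)$ is $L'$-surviving, and therefore $(z,\rho(L'),u_j+T(L'))$ is a regular block. The core of this block has radius at least $10\theta^2\delta L$, so it contains the origin. Since $T(L')\le10\delta L$, (R1) shows that the origin has type $2$ throughout
$$[u_j+10\delta L,\ u_j+(12\delta-2\kappa)L].$$
This subinterval of $[0,2L]$ is longer than $\delta L$, contrary to our assumption. So \eqref{eq:early} holds.

By \eqref{eq:early} and (R2), and since $\theta\rho(L)-L/2\ge L/4$, the ball $B(y_j,L/4)$ is of type $3$ throughout $[u_j+13\delta L,\,u_j+L/2]$. For $k>j$, the time $u_k$ belongs to this interval, and $y_k$ has type $2$ at time $u_k$. Hence $\|y_k-y_j\|>L/4$.

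The $17^d+1$ balls of $\mathbb R^d$ with centers $y_j$ and radius $L/8$ are thus disjoint. They all lie in the ball of radius $17L/8$ around the origin. Comparing volumes, we reach a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:invariant}]
By translation invariance of the dynamics we may take $x=0$. Fix an even integer $K\ge4/\delta$. The intervals $(jK^k,(j+1)K^k]$, $j\ge0$, are said to be of generation $k$. Each one is the union of $K$ intervals of generation $k-1$, its children. We apply the Markov property and Lemma \ref{lem:gap} with $2L=K^k$, noting that $\delta L\geq2K^{k-1}$. For $k$ large, we find that with probability at least $1-(K^k/2)^{-4}$, a given interval of generation $k$ has a child in which the origin does not flip.

Let $t=K^{2n}$ with $n$ large. The interval $(0,t]$ contains at most $K^n$ intervals of generations $n+1,\dots,2n$. With probability at least $1-K^{-3n}$, each of them has a child without flips. On this event, flips occur in at most $(K-1)^n$ of the $K^n$ intervals $I\subset(0,t]$ of generation $n$. If $Z_I$ is the number of flips of the origin in $I$, it follows that
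$$\sum_I\pr(Z_I>0)\le2(K-1)^n .$$
Also, $Z_I$ is at most the number of arrows that end at the origin during $I$, so $\E Z_I^2\le CK^{2n}$. By the Cauchy--Schwarz inequality,
$$
\E N_t(0)\le\Big(\sum_I\E Z_I^2\Big)^{1/2}\Big(\sum_I\pr(Z_I>0)\Big)^{1/2}\le CK^{2n}(1-1/K)^{n/2}=Ct^{1-\alpha},
$$
where $\alpha=-\log(1-1/K)/(4\log K)>0$. Since $N_t(0)$ is nondecreasing in $t$, the bound extends to all $t\ge1$ after increasing $C$.

Finally, let $\nu$ be an invariant measure, and let $c(x,\zeta)$ be the total flip rate at $x$. If $\zeta_0$ has law $\nu$, then
$$t\int c(x,\zeta)\,d\nu(\zeta)=\E N_t(x)\le Ct^{1-\alpha}\qquad\text{for all }t\ge1.$$
So, $\nu$-almost surely, $c(x,\zeta)=0$ for every $x$. Of any two different types, one invades the other. Hence, $\nu$-almost surely, no two neighbors have different types, and $\nu$ is a convex combination of $\mu_1$, $\mu_2$ and $\mu_3$. Conversely, every such combination is invariant.
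\end{proof}

\end{document}
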